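# Linear Pseudogap of the Fermionic Ising Spin Glass at Arbitrary Filling and Magnetic Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the density of states of the infinite-range fermionic Ising spin glass lies between two constant multiples of $(|\epsilon|+T)/J^2$ at low energy and temperature. This holds on both sides of the Fermi level, for every chemical potential and magnetic field with a magnetic ground state, and the constants depend on neither. No replica or scaling ansatz is used. The linear pseudogap of the Sherrington–Kirkpatrick ground state follows. For nearest-neighbor Gaussian couplings, the density of states at the Fermi level is shown to be strictly positive.

---

Several doped and amorphous insulators cross over to activated conduction near their spin freezing temperature, with an activation energy that a magnetic field reduces. Oppermann and Rosenow [1], who list these experiments, attributed the effect to a gap that spin glass order opens in the fermionic density of states (DoS). Their replica-symmetric solution at half filling has a hard gap that shrinks with the field. They found that replica symmetry breaking (RSB) softens it to a pseudogap [1,2], and conjectured that a finite coordination number $z$ gives $\rho\sim\epsilon^{z/2}$.

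Pérez Castillo and Sherrington [3] showed that the DoS is a classical distribution of local fields. In the Sherrington–Kirkpatrick (SK) model this distribution is expected to vanish linearly. The evidence comes from stability arguments [4], numerical solution of the Parisi equations [5], and a scaling ansatz that also applies to electron glasses [6]. Away from half filling, pseudogaps were seen in numerical solutions of the TAP equations [7]. They were also inferred from finite-step RSB, assuming that the nonequilibrium susceptibility vanishes [8].

Rigorous work has recently determined the structure of the SK Parisi measure [9,10]. In zero field it gives $T^2<1-q_{EA}<2T^2$ [10] and endpoint bounds on the zero-temperature order parameter [11]. Limit laws for local fields are studied in [12]. We know of no proof of the linear law, even for the SK model.

This Letter proves the law throughout the magnetic phase, including its thermal filling. The model is
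$$\mathcal H=-U(S)-\mu\sum_i n_i,\qquad U(S)=\sum_{i<j}J_{ij}S_iS_j+H\sum_iS_i,$$
with $S_i=n_{i\uparrow}-n_{i\downarrow}$ and independent centered Gaussian $J_{ij}$ of variance $J^2/N$. Let $h_i=H+\sum_jJ_{ij}S_j$. Since $[\mathcal H,c^\dagger_{i\sigma}]=-(\mu+\sigma h_i)c^\dagger_{i\sigma}$, the spin-summed DoS at energy $\epsilon$ from the Fermi level is [3]
$$\rho_N(\epsilon)=\frac1N\sum_{i}\sum_{\sigma=\pm}\mathbb E\langle\delta(\epsilon+\mu+\sigma h_i)\rangle .\tag{1}$$
We call the ground state magnetic if
$$e:=\liminf_N N^{-1}\,\mathbb E\max_S\Big[U(S)-|\mu|\sum_iS_i^2\Big]>0,$$
that is, if its energy lies extensively below that of the filled and the empty state.

Our main result is the following. *There are absolute constants $c,C>0$ such that, whenever $e>0$, there exist $\epsilon_0,T_0>0$, depending on $\mu,H,J$, for which every weak limit point $\rho$ of $\rho_N$ satisfies*
$$c\,\frac{|\epsilon|+T}{J^2}\le\rho(\epsilon)\le C\,\frac{|\epsilon|+T}{J^2},\qquad |\epsilon|\le\epsilon_0,\quad 0<T\le T_0 .\tag{2}$$
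The bounds pass to the limit $T\to0$, and they allow for phase coexistence. *For $\mu=H=0$ they also hold with $T=0$ set before $N\to\infty$, which is the SK ground state.*

We first derive consequences of the Parisi formula. Steps i)–iii) then identify $\rho$ with the density of a diffusion, and steps iv)–viii) bound that density. We set $J=1$, $\beta=1/T$ and, by particle–hole symmetry, $\mu\ge0$. The letters $c,C$ denote absolute constants that may change from line to line. The threshold for "small $T$" may depend on $\mu$ and $H$.

Summing over empty and doubly occupied states gives the Ghatak–Sherrington weight $e^{\beta U}\nu^{\otimes N}$, with $\nu=2\cosh(\beta\mu)\delta_0+\delta_1+\delta_{-1}$. Put $R=N^{-1}\sum_iS_i^2$. With probability tending to one, the coupling matrix has norm at most 3, and we work on this event. Then $U\le(\frac32+|H|)NR$, while thermal states lie within $O(T)N$ of the ground state energy. For small $T$, therefore, $R\ge u_0:=e/(3+2|H|)$ with probability tending to one.

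For the moment let $\nu$ be any finite measure on $[-1,1]$ with atoms at $0,\pm1$. Let $\gamma:[0,u]\to[0,\beta]$ be nondecreasing and right-continuous, with $\gamma(u)=\beta$. The measure $d\gamma$ includes an atom $\gamma(0)$ at zero. With primes denoting $x$-derivatives, define
$$\partial_t\Phi+\tfrac12(\Phi''+\gamma\Phi'^2)=0,\qquad \Phi(u,x)=f(x):=T\log\int e^{\beta(sx+\lambda s^2)}\nu(ds),$$
$$\mathcal P(u;\gamma,\lambda)=\Phi(0,H)-\lambda u-\tfrac12\int_0^ut\gamma(t)\,dt .\tag{3}$$
Panchenko [13, Theorem 1] proved that the pressure $(T/N)\,\mathbb E\log Z$, restricted to $|R-u|\le\delta$, tends to $\mathcal P(u):=\inf_{\gamma,\lambda}\mathcal P(u;\gamma,\lambda)$ as $N\to\infty$ and then $\delta\to0$. By Gaussian concentration the same holds in probability, so $R$ concentrates on the maximizers of $\mathcal P(u)$.

We use the standard calculus of the Parisi equation [14]. The $x$-derivatives of $\Phi$ are bounded and continuous, $|\Phi'|\le1$, and
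$$\Phi(0,H)=\sup_{m}\mathbb E\Big[f\Big(H+\int_0^u\gamma m_t\,dt+W_u\Big)-\tfrac12\int_0^u\gamma m_t^2\,dt\Big].$$
Here $W$ is Brownian motion and $m$ ranges over adapted controls with $|m|\le1$. Hence $\Phi$ is convex in $x$, and (3) is continuous in all parameters and convex in $(\gamma,\lambda)$. For $0<u<1$ minimizers exist, with $\lambda$ locally bounded.

Let
$$dX_t=\gamma(t)\Phi'(t,X_t)\,dt+dW_t,\qquad X_0=H,$$
and draw a final spin $S$ with law proportional to $e^{\beta(sX_u+\lambda s^2)}\nu(ds)$. Write $\mathcal F_t$ for the history of $X$. Then $M_t=\Phi'(t,X_t)=\mathbb E[S|\mathcal F_t]$. The function $V(t)=\mathbb E\operatorname{Var}(S|\mathcal F_t)$ has derivative $-\mathbb E\Phi''(t,X_t)^2$. Linearizing the Parisi equation gives
$$\delta\Phi(0,H)=\mathbb E\,\delta f(X_u)+\tfrac12\int\delta\gamma\,\mathbb EM_t^2\,dt.$$

At a minimizer, varying $\lambda$ gives $\mathbb ES^2=u$. Varying $\gamma$ shows that each point $q$ in the support of $d\gamma$ minimizes $G(t)=\int_t^u[u-t'-V(t')]\,dt'$. Since $V(u)>0$ and $V(0)\le u$, we have $q<u$, and the first- and second-order conditions hold even if $q=0$. Thus
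$$V(q)=u-q,\qquad \mathbb E\Phi''(q,X_q)^2\le1,\qquad V\big(q+\tfrac14(u-q)\big)\ge\tfrac13(u-q).\tag{4}$$
The last inequality follows from $G(q)\le G(u)=0$ because $V$ decreases.

For a bounded function $\varphi$, let $\pi(t,x)=\mathbb E[\varphi(S)|X_t=x]$ and $k_t=\operatorname{Cov}(\varphi(S),S|\mathcal F_t)$. By Itô's formula, $\pi'(t,X_t)$ and $k_t$ have drifts $-\gamma\Phi''\pi'$ and $-\Phi''\pi'$. Also $\pi'(u,X_u)=\beta k_u$. Integration by parts gives
$$\pi'(t,X_t)=\gamma(t)k_t+\mathbb E\Big[\int_{(t,u]}k_{t'}\,d\gamma(t')\,\Big|\,\mathcal F_t\Big].\tag{5}$$
Put $L(t)=\int_t^u\gamma\,dt'$. Taking $\varphi(S)=S$ and using (4), we obtain
$$\mathbb E\Phi''(q,X_q)=L(q),\qquad L(0)\le1 .\tag{6}$$
The second statement is the first one at the lowest support point, combined with (4).

We now relate $X_u$ to the local fields. Return to the three-state $\nu$, and let $u_*$ lie in the support of a limit law of $R$. Then $u_*\ge u_0$, and $u_*$ maximizes $\mathcal P$. Moreover $u_*<1$. Indeed, $N^{-1}\sum h_i^2$ is bounded, and given the other spins, $S_i$ vanishes with probability bounded below when $h_i$ is bounded. So $\mathbb E\langle\chi(R)(1-R)\rangle\ge{\rm const}\cdot\mathbb E\langle\chi(R)\rangle-o(1)$ for every continuous $\chi\ge0$.

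For a bounded 1-Lipschitz $F$, put $F_N=N^{-1}\sum_iF(h_i)$. We claim that there is a minimizer $(\gamma,0)$ at $u_*$ such that, for every such $F$ and every $\delta>0$, some $\delta'>0$ gives
$$\Pr\big(|R-u_*|\le\delta',\ |F_N-\mathbb EF(X_{u_*})|>\delta\big)\to0 .\tag{7}$$

**i)** The empirical law of the spins is determined first. Take any $\nu$ as above, any $u\in(0,1)$ and any minimizer. Replace $\nu$ by $e^{\beta\kappa\varphi}\nu$ and keep $(\gamma,\lambda)$ fixed. This bounds the new pressure by $\mathcal P(u)+\kappa\,\mathbb E\varphi(S)+o(\kappa)$. Apply the exponential Markov inequality with both signs of $\kappa$. In a small window about $u$, configurations with $|N^{-1}\sum\varphi(S_i)-\mathbb E\varphi(S)|>\delta$ then have pressure strictly below $\mathcal P(u)$.

We also need a counting estimate. Changing at most $\alpha N$ spins changes $U/N$ and $F_N$ by $o(1)$ as $\alpha\to0$. The configurations within $\alpha N$ changes of a given $S\in\{0,\pm1\}^N$ have a priori weight at most $e^{o(1)N}$ times that of $S$, at fixed $T$.

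**ii)** Next we probe the fields with dilute test spins, in the spirit of Widom's insertion method [15]. Add $\eta$ times Lebesgue measure on $[-1,1]$ to $\nu$, and call the resulting pressure $\mathcal P_\eta(u)$. Multiply the Gibbs weight by $e^{-\beta N(R-v)^2}$. Choose $|v-u_*|\le\eta$ so that $\mathcal P_\eta(u)-(u-v)^2$ has a unique maximizer $u_\eta$. By convexity of $\max_u[\mathcal P_\eta(u)-u^2+2uv]$ in $v$, only countably many $v$ are excluded. Then $R\to u_\eta$ in probability.

Configurations with more than $\alpha N$ test spins carry a factor $\eta^{\alpha N}$. The counting estimate therefore gives $\max\mathcal P_\eta\to\max\mathcal P$ as $\eta\to0$. Since $\mathcal P_\eta\ge\mathcal P$, it follows that $u_\eta\to u_*$.

Some minimizer at $u=u_\eta$ has $\lambda=\lambda_\eta:=-2(u_\eta-v)$. To see this, note that by (4) the support of a minimizer at $u+\delta$ stays at least $V(u+\delta)\ge{\rm const}$ below $u+\delta$. For small $\delta$ of either sign we may thus take $\gamma=\beta$ between $u$ and $u+\delta$. Gaussian integration over this interval gives
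$$\mathcal P_\eta(u+\delta;\gamma,\lambda)=\mathcal P_\eta(u;\gamma,\lambda+\tfrac12\beta\delta)-\lambda\delta-\tfrac14\beta\delta^2 .$$
Maximality of $u_\eta$ then forces $(\lambda-\lambda_\eta)\delta\ge-O(\delta^2)$. Letting $\delta\to0^\pm$ produces minimizers at $u_\eta$ with $\lambda\ge\lambda_\eta$ and with $\lambda\le\lambda_\eta$. A convex combination has $\lambda=\lambda_\eta$.

Given the other spins, $S_i$ asymptotically has density $e^{\beta[sh_i+\lambda_\eta s^2-f(h_i)]}$ with respect to the a priori measure. Let $Q$ be a limit law of $h_i$. Comparing the resulting law of $S_i$ with i) gives
$$\int e^{\beta[sx-f(x)]}Q(dx)=\mathbb E\,e^{\beta[sX_{u_\eta}-f(X_{u_\eta})]}\qquad\text{for almost all }s\in[-1,1].$$
By uniqueness of Laplace transforms, $Q$ is the law of $X_{u_\eta}$. Along a sequence $\eta\to0$, these minimizers converge to a minimizer $(\gamma,0)$ at $u_*$, and the laws of $(S,X_{u_\eta})$ converge with them.

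**iii)** It remains to remove the test spins. In the original model, the logarithm of the Gibbs probability of $S$ is concave in the couplings. Conditionally on $S$, the variables $\sqrt NJ_{ij}$ thus have a standard Gaussian density times a log-concave factor. Such measures obey Gaussian concentration [16], and $F_N$ has Lipschitz constant $\sqrt{2/N}$ in these variables. Hence
$$\Pr\big(|F_N-\bar F_N(\theta)|>\delta\big)\le2e^{-N\delta^2/4}.\tag{8}$$
Here $\bar F_N$ is the conditional mean. By permutation symmetry it depends only on the frequencies $\theta$ of the three spin values.

Choose attainable frequencies $\theta_N$ converging to the law of $S$ for $(u_*,\gamma,0)$. Consider a sample of the original model with $R$ close to $u_*$, or a sample of the test-spin model with small $\eta$. By i), apart from an event of vanishing probability, either sample can be given frequencies $\theta_N$ by changing at most $\alpha N$ spins.

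The test-spin pressure is at least $\max\mathcal P-\eta^2$. By the counting estimate, either modified sample therefore has probability at most $e^{o(1)N}$ times its original Gibbs probability, where $o(1)\to0$ with $\alpha$ and $\eta$. The bound (8) absorbs this factor, so in both models $F_N$ is close to the same number $\bar F_N(\theta_N)$. Step ii) identifies this number as approximately $\mathbb EF(X_{u_*})$, which proves (7).

Now cover the support of the limit law of $R$ by finitely many windows. It suffices to prove (2) for $p(\mu+\epsilon)+p(-\mu-\epsilon)$, where $p$ is the density of $X_u$, uniformly over $u\ge u_0$ and over minimizers with $\lambda=0$.

From here on, let $p_t$ be the density of $X_t$, let $\pi_s(t,x)=\Pr(S=s|X_t=x)$, and let $p^s=p\,\pi_s(u,\cdot)$. For $0<g\le\beta$, the point $q(g)=\inf\{t:\gamma(t)\ge g\}$ lies in the support. Put $\tau(g)=u-q(g)$, with $\tau(g)=0$ for $g>\beta$. Then
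$$L(t)=\int_0^\infty\min(u-t,\tau(g))\,dg,\qquad\text{and we define}\quad\Lambda(g)=\int_g^\infty\tau(g')\,dg' .$$

**iv)** Our main tool compares the density at two points. Girsanov's formula and integration by parts give
$$p_t(x)=\frac{e^{-(x-H)^2/2t}}{\sqrt{2\pi t}}\;\mathbb E\exp\int_{[0,t]}\Big[\Phi(t,x)-\Phi\big(t',H+\tfrac{t'}t(x-H)+b_{t'}\big)\Big]d\gamma(t'),\tag{9}$$
where $b$ is a Brownian bridge on $[0,t]$. At $t=u$, multiplication by $\pi_s$ cancels the factor $e^{\beta f(x)}$. Since $\Phi$ is convex, Prékopa's theorem [16] shows that *each $p^s$ is log-concave*. The related weighted density $p_te^{-\gamma\Phi}$ is used in [10].

Differentiating (9) gives
$$\frac{p_t'(x)}{p_t(x)}=-\frac{x-H}t+\mathbb E\Big[\int_{[0,t]}\Big\{(M_t-M_{t'})+\big(1-\tfrac{t'}t\big)M_{t'}\Big\}d\gamma(t')\,\Big|\,X_t=x\Big].$$
The second term in braces contributes at most $L(0)/t\le1/t$ in absolute value. In the first, substitute $t'=q(g')$ and fix $g>0$. The levels $g'\le g$ contribute at most $2g$. For integer spins,
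$$\mathbb E|M_t-M_{t'}|\le\mathbb E|S-M_{t'}|\le2V(t').$$
By (4), the levels $g'>g$ therefore contribute to $p_t'$ a function of $L^1$ norm at most $2\Lambda(g)$. Gronwall's inequality yields
$$p_t(x)\le e^{(B+2g)|x-y|}\,\big[p_t(y)+2\Lambda(g)\big]\tag{10}$$
for $t\ge u/2$, $|y|\le\mu+1$ and all $x$, where $B=2(\mu+|H|+2)/u_0$.

**v)** We next show that
$$\tau(g)\le A^2/g^2\qquad\text{for all }g>g_1,\tag{11}$$
with $A\ge1$ absolute and $g_1$ depending only on $B$. Suppose first that (11) holds for some pair $(A,g_1)$. For a support point $q$, put $r=\sqrt{u-q}$ and $\ell=Ar+T$, and assume
$$\ell\le1/[16(B+g_1)].\tag{12}$$
Then $q\ge u/2$ and $L(q)\le g_1r^2+2Ar\le3\ell$.

For $\sigma=\pm1$ define
$$\psi_\sigma=\sqrt{\pi_\sigma(1-\pi_\sigma)},\qquad \Psi(t)=\sum_\sigma\mathbb E\psi_\sigma(t,X_t).$$
Since $\psi_\sigma\le\frac12$, we have $V\le\Psi\le1$. At time $u$, because $1/\ell\le\beta$,
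$$\pi_\sigma\le e^{(\sigma x-\mu)/\ell},\qquad 1-\pi_\sigma\le3e^{-(\sigma x-\mu)/\ell}.$$
Between $q$ and $u$ the drift is at most $3\ell$ and the noise has variance $r^2\le\ell^2$. Hence
$$\psi_\sigma(q,x)^2\le3e^{7/2}\,e^{-|x-\sigma\mu|/\ell}.\tag{13}$$

Equation (5) with $\varphi=\mathbf 1_{S=\sigma}$ gives $\sigma\pi_\sigma'\ge\gamma\psi_\sigma^2$. As $\Phi''=\pi_+'-\pi_-'$, Eq. (6) implies $\int p_q|\pi_\sigma'|\,dx\le3\ell$. So some $y$ with $\frac14\le\pi_\sigma(q,y)\le\frac34$ has $p_q(y)\le6\ell$. By (13), $|y-\sigma\mu|\le7\ell\le1$.

Use (10) with $g=1/(16\ell)$, for which $\Lambda(g)\le16A^2\ell$. It gives $p_q(x)\le CA^2\ell\,e^{|x-\sigma\mu|/4\ell}$. Together with (13),
$$\Psi(q)\le CA^2\ell^2 .\tag{14}$$

On the other hand, $\psi_\sigma(t,X_t)$ has drift $-\pi_\sigma'^2/(8\psi_\sigma^3)\le-\gamma^2\psi_\sigma/8$. With $a=\gamma(q)r$, the last inequality of (4) gives
$$r^2/3\le\Psi(q+r^2/4)\le e^{-a^2/32}\,\Psi(q).$$
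If $a\ge1$, then $T\le1/\gamma(q)\le r$, so $\ell\le2Ar$ and
$$e^{a^2/32}\le CA^4.\tag{15}$$

Start with $g_1=0$ and $A=\max(1,\sup_gg\sqrt{\tau(g)})$, which is finite. Where (12) fails, $\Psi\le1\le(16B\ell)^2$. So (15) holds at every support point with $a\ge1$, with a $B$-dependent constant. Since $g\sqrt{\tau(g)}\le a$ at $q=q(g)$, taking the supremum bounds $A$ in terms of $B$ alone.

Now iterate. If (11) holds for $(A,g_1)$, then $q(g)$ satisfies (12) for $g>g_2:=16(A^2+1)(B+g_1)$. By (15), Eq. (11) holds for the pair $(\sqrt{C\log2A},\,g_2)$. After a number of steps depending only on $B$, the constant $A$ is absolute. We fix this final pair $(A,g_1)$.

**vi)** The upper bound in (2) follows. For small $T$, we have $V(u)\le\tau(\beta)\le A^2T^2$. Also $\operatorname{Var}(S|X_u=x)\ge c$ for $\sigma x\in[\mu,\mu+T]$. So this interval contains a point where $p\le CT$, and (10) gives
$$p(x)\le e^{(B+2g)(|x-\sigma\mu|+T)}\,[CT+2\Lambda(g)]\qquad(g>0,\ \sigma=\pm1).\tag{16}$$
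Choosing $1/g=|\epsilon|+T\le1/(B+g_1)$, we obtain $p(\sigma(\mu+\epsilon))\le C(|\epsilon|+T)$.

**vii)** For the lower bound we show that each support point produces soft sites, and that support points occur on all scales. Let $r_0=1/[16(A+1)(B+g_1)]$. Take a support point $q$ with $T\le r\le r_0$, so that (12) holds and $\Psi(q)\le Cr^2$.

Continue $X$ from time $q$ in two conditionally independent copies, with final spins $S^1,S^2$. Since $\mathbb E(S^1-S^2)^2=2r^2$, there is a sign $\sigma$ for which the event $\{S^1=\sigma\ne S^2\}$ has probability at least $r^2/8$. Given $X_q$, its probability is $\psi_\sigma^2$. We discard two parts of this event.

- The part with $|X_q-\sigma\mu|>Kr/2$ has probability at most $Ce^{-cK}\Psi(q)$, by (13).
- The part where either copy moves by more than $Kr/2$ has probability at most $\mathbb E\min(\psi_\sigma^2,\delta_K)\le\sqrt{\delta_K}\,\Psi(q)$. Here $\delta_K$ bounds the conditional probability of such a move. It tends to zero as $K\to\infty$, because drift and noise are $O(r)$.

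For an absolute $K$, probability $r^2/16$ remains. So there are points $y_1,y_2$ within $Kr$ of $\sigma\mu$ such that
$$p^\sigma(y_1)\ge cr,\qquad\text{and}\qquad p^0(y_2)\ge cr\ \text{ if }Kr\le\mu .\tag{17}$$
The second bound uses $\pi_{-\sigma}\le\pi_0$ at time $u$ for $\sigma x\ge0$.

Suppose that $q$ is followed by a gap in the support, ending at $q'=u-r'^2$. For $g=\gamma(q)$ we have $g\le A/r$ by (11), and $\Lambda(g)\le L(q')\le3Ar'$. Comparing (16) at $y_1$ with (17) gives
$$r\le C(T+r').\tag{18}$$

To start this chain, let $q'$ be the first support point with $r'\le r_0$. It exists because $\tau(\beta)\le A^2T^2$. Since $L(0)\le1$, the mass of $d\gamma$ below $q'$ is at most $r_0^{-2}$, and so $\Lambda(r_0^{-2})\le3Ar'$. But $|X_u-H|\le1+|W_u|$, so $p\ge1/8$ somewhere in $|x-H|\le3$. For small $T$, Eq. (16) therefore forces $r'\ge r_1(\mu,H)>0$.

Together with (18) and $\tau(\beta)\le A^2T^2$, this gives an absolute $C_1$ with the following property:
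$$\text{for each }d\in[C_1T,r_1],\text{ some support point has }d/C_1\le r\le d .\tag{19}$$

**viii)** Log-concavity turns (17) into a pointwise bound, once we have reference points away from the thresholds $\pm\mu$. Below, $b_1,b_2>0$ depend only on $\mu$ and $H$.

Since $|X_u-H-W_u|\le1$ and $u\ge u_0$, for each $\sigma$ there is a point $y_\sigma$ with $\sigma y_\sigma\ge\mu+1$ and $p^\sigma(y_\sigma)\ge b_1$. If $\mu>0$, apply (17) and (19) at a small fixed scale $d$. This gives a point $y_0$ near $\pm\mu$ with $p^0(y_0)\ge b_1$, after decreasing $b_1$. For small $T$, the upper bound of vi) and the inequality $\pi_0(u,x)\le2e^{-\beta(|x|-\mu)}$ imply $|y_0|\le\mu-b_2$.

Now let $KC_1T\le|\epsilon|\le\epsilon_0$, with $\epsilon_0$ small. Take $d=|\epsilon|/K$ in (19), with the corresponding sign $\sigma$ and points $y_1,y_2$.

- If $\epsilon>0$, the point $\sigma(\mu+\epsilon)$ lies between $y_1$ and $y_\sigma$.
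- If $\epsilon<0$ and $\mu>0$, it lies between $y_2$ and $y_0$.

Log-concavity of $p^\sigma$ or $p^0$ gives $p(\sigma(\mu+\epsilon))\ge\min(cr,b_1)\ge c|\epsilon|$. For $\mu=0$ the DoS is even, so $\epsilon>0$ suffices.

Finally, let $|\epsilon|<KC_1T$. Apply (10) with $g=\beta$, where $\Lambda=0$, to compare with $\epsilon=KC_1T$. This gives $p(\sigma(\mu+\epsilon))\ge cT$ and completes the proof of (2).

Two properties of the order parameter come with the proof. By (19), the number of RSB levels grows at least like $\log(1/T)$. With $q_{EA}=q(\beta)$, Eqs. (2), (4) and (11) give $cT^2\le V(u)\le u-q_{EA}\le CT^2$. The nonequilibrium susceptibility $\beta(u-q_{EA})$ thus vanishes linearly in $T$ at every filling in the magnetic phase, which establishes the assumption made in [8].

We turn to the exact ground state at $\mu=H=0$. In this argument $o(1)$ refers to $T\to0$ after $N\to\infty$, and $F$ is even. By gauge symmetry, $\bar F_N$ takes one value on all of $\{\pm1\}^N$. By vi), a thermal sample has $o(1)N$ zero spins. Replace them one at a time by the sign of their current field, which never lowers $U$. The filled sample then has probability at most $e^{o(1)N}$ times its Gibbs probability, so (8) applies to it. The same map shows that $Z\le e^{o(1)N}Z_{SK}$.

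Let $\mathcal A$ be the set of SK configurations with $U\ge\max U-TN$. Then $Z_{SK}\le(|\mathcal A|+1)e^{\beta\max U}$. Adding $\sqrt T$ times an independent copy $U'$ of $U$ multiplies the expected maximum by $\sqrt{1+T}$. Hence $\mathbb E\max_{\mathcal A}U'\le C\sqrt T\,N$.

Take a maximal subset of $\mathcal A$ whose members differ, up to a global flip, in at least $\sqrt TN$ sites. By Sudakov's inequality [16], its expected log-cardinality is at most $CT^{1/4}N$. Thus $\mathbb E\log|\mathcal A|=o(1)N$.

With probability $1-o(1)$, the ground state therefore has Gibbs probability at least $e^{-o(1)N}$, and (8) applies to it too. The thermal and ground-state averages of $F_N$ agree up to $o(1)$, which proves (2) at $T=0$.

A finite interaction range does not restore the gap. Consider independent centered Gaussian nearest-neighbor bonds of unit variance on a periodic hypercubic lattice with $z\ge4$. *For every $\mu$ and $H$, the averaged DoS is bounded below by a positive constant for $|\epsilon|\le1$ and $0\le T\le1$, uniformly in large volumes.* A nonzero $\rho(0)$ was observed numerically for Ising ground states in zero field [17].

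For the proof take $H\ge0$ and put $w=|\mu|+H+1$. Fix a site $i$, and let $D$ be a cube centered at $i$ with $i$ removed. This set is connected. If $H>0$, choose it so large that $H|D|\ge zw+2$. Consider the event that

- the bonds at $i$ lie in $[-w,w]$,
- the bonds leaving the cube have total absolute value at most 1, and
- the bonds inside $D$ exceed a large constant.

On this event, with Gibbs probability at least $\frac12$, all spins of $D$ equal $+1$ if $H>0$, or share a common sign if $H=0$. Then $|h_i|=|H+Y|$ with $Y=\sum_jJ_{ij}$. Restricted to the event, $Y$ has a density bounded below on $[-w,w]$, independently of the volume. Equation (1) gives the claim. The conjectured law $\rho\sim\epsilon^{z/2}$ therefore fails as $\epsilon\to0$.

These results constrain the interpretation of the experiments. With Gaussian exchange, the equilibrium DoS of this model has no hard gap, either in the infinite-range magnetic phase or on hypercubic lattices. In the infinite-range model, field and doping may change the width $\epsilon_0$ of the pseudogap, but they change its slope by at most a universal factor. An activation energy would have to come from ingredients not treated here, such as polarons, on-site repulsion or nonequilibrium occupation.

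We have not shown that $\rho(\epsilon)/|\epsilon|$ has a limit at $T=0$. Its value, about $0.6/J^2$ in the SK model [4–6], still rests on numerics and the scaling ansatz.

---

[1] R. Oppermann and B. Rosenow, Phys. Rev. Lett. **80**, 4767 (1998); cond-mat/9704047.

[2] R. Oppermann and B. Rosenow, Europhys. Lett. **41**, 525 (1998).

[3] I. Pérez Castillo and D. Sherrington, cond-mat/0506514.

[4] D. J. Thouless, P. W. Anderson and R. G. Palmer, Phil. Mag. **35**, 593 (1977); R. G. Palmer and C. M. Pond, J. Phys. F **9**, 1451 (1979).

[5] H.-J. Sommers and W. Dupont, J. Phys. C **17**, 5785 (1984); M. Thomsen et al., Phys. Rev. B **33**, 1931 (1986). The description of local fields through the Parisi equations goes back to these works.

[6] S. Pankov, Phys. Rev. Lett. **96**, 197204 (2006); M. Müller and S. Pankov, Phys. Rev. B **75**, 144201 (2007).

[7] M. Rehker and R. Oppermann, J. Phys.: Condens. Matter **11**, 1537 (1999).

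[8] H. Feldmann and R. Oppermann, cond-mat/9910119.

[9] A. Auffinger, W.-K. Chen and Q. Zeng, arXiv:1703.06872; P. Lopatto, arXiv:2607.11756 and arXiv:2610.00127.

[10] H.-B. Chen, arXiv:2607.18032.

[11] D. Herman, S. Chakrabarti, J. L. Kim and G. Ozgul, arXiv:2611.05446, Proposition 7.2.

[12] S. Chatterjee, arXiv:0706.3500; Y. Chen and K. Fierro, arXiv:2608.10515.

[13] D. Panchenko, math/0405362.

[14] A. Auffinger and W.-K. Chen, Commun. Math. Phys. **335**, 1429 (2015), and Probab. Theory Relat. Fields **161**, 817 (2015); A. Jagannath and I. Tobasco, ibid. **167**, 615 (2017). The SK versions of the first two relations in (4) are due to these authors.

[15] B. Widom, J. Chem. Phys. **39**, 2808 (1963).

[16] M. Ledoux, *The Concentration of Measure Phenomenon* (AMS, 2001); A. Prékopa, Acta Sci. Math. (Szeged) **34**, 335 (1973); M. Ledoux and M. Talagrand, *Probability in Banach Spaces* (Springer, 1991).

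[17] S. Boettcher, H. G. Katzgraber and D. Sherrington, arXiv:0711.3934.
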